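\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Hs}{\mathscr H}
\newcommand{\CC}{\mathscr C}
\newcommand{\Dom}{\mathscr D}
\newcommand{\En}{\mathscr E}
\newcommand{\Se}{\mathcal S}
\newcommand{\Cr}{\mathsf C}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\wick}[1]{{:}#1{:}}

\begin{document}
\title{Stabilization and control of semilinear evolution equations\\ for the Anderson Hamiltonian in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
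We prove that a white noise potential on the three dimensional torus removes the geometric control condition. Almost surely, the linear and the defocusing cubic wave equations for the Anderson Hamiltonian are observable, exactly controllable and exponentially stabilizable from every non-empty open set. We also prove unique continuation for this operator.
\end{abstract}
\tableofcontents

\section{Introduction}

This paper concerns the long time behaviour of the random equations
\begin{align}
\partial_t^2u+Hu+u^3&=0,\label{nlw}\\
\partial_t^2u+Hu+a(x)\partial_tu+u^3&=0\label{dnlw}
\end{align}
on $\T^3=\R^3/\Z^3$, and of their linear and Schr\"odinger counterparts. The function $a\ge0$ is a damping, and
\[H=-\Delta+\xi+\infty\]
is the renormalized Anderson Hamiltonian, shifted by a random constant so that $H\ge1$. The potential is a white noise, $\E\,\xi(x)\xi(y)=\sigma^2\delta(x-y)$, of arbitrary strength $\sigma>0$. The energy of a solution is
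\[E(u)=\tfrac12\|\partial_tu\|_{L^2}^2+\tfrac12\|\sqrt Hu\|_{L^2}^2+\tfrac14\|u\|_{L^4}^4 .\]

The operator was constructed by Allez and Chouk \cite{AC} in dimension two, and by Gubinelli, Ugurcan and Zachhuber \cite{GUZ} and Labb\'e \cite{La} in dimension three. The dispersive theory begins with Debussche and Weber \cite{DW} and with \cite{GUZ}, where \eqref{nlw} is solved globally. It now includes Strichartz estimates \cite{MZ1,DJZ}, invariant measures \cite{BDZ} and equations on the full space \cite{MZ2}. These works recover, in spite of the noise, properties that hold for smooth potentials. We establish a property that holds because of the noise.

For a smooth potential, waves can be observed, controlled or uniformly damped from an open set $\omega$ essentially if and only if every geodesic meets $\omega$. This is the geometric control condition of Rauch and Taylor \cite{RT} and Bardos, Lebeau and Rauch \cite{BLR}. Its necessity comes from solutions concentrated along a ray \cite{Ra,BG}. It fails for every small ball of the torus, where the decay is then only polynomial and requires extra regularity of the data \cite{AL}. The uniform stabilization theorems for semilinear waves of Dehman, Lebeau and Zuazua \cite{DLZ} and Joly and Laurent \cite{JL} assume this condition.

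Our main results, Theorems \ref{thm:lin} and \ref{thm:nl}, show that with white noise no geometric condition is needed. The following statements hold almost surely, for all non-empty open sets $\omega\subset\T^3$ at once and for solutions of energy at most an arbitrary $E_0$.
\begin{itemize}
\item Solutions of \eqref{nlw} cannot avoid $\omega$: there are $T$ and $C$ with $E(u)\le C\int_0^T\!\int_\omega|\partial_tu|^2$.
\item If $a$ is bounded below on $\omega$, solutions of \eqref{dnlw} satisfy $E(u)(t)\le Ce^{-\beta t}E(u)(0)$.
\item Any two states can be joined in finite time by a force supported in $\omega$.
\end{itemize}
Proposition \ref{prop:fail} shows that the linear versions of these statements fail for every bounded potential, hence for every mollification of $\xi$, and also for white noise on $\T^2$. We further obtain controllability in arbitrarily short time for the linear Schr\"odinger and heat equations (Corollary \ref{cor:sh}), and for the cubic Schr\"odinger equation with small data (Theorem \ref{thm:nls}).

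The physical reason is that a wave of frequency $\lambda$ in dimension $d$ is scattered by white noise at a rate of order $\sigma^2\lambda^{d-3}$. For $d=3$ the mean free path stays bounded at high frequency, so no beam survives. This is only a heuristic. Observability concerns the worst initial datum, which may be tuned to the realization of the noise, and it does not follow from averaged transport results such as \cite{EY}. What is needed is a bound on an operator norm with no logarithmic loss. We prove it in Theorem \ref{thm:res}:
\[\|(H-\lambda^2-i\lambda a)^{-1}\|_{L^2\to L^2}\le C\lambda^{-1}.\]
The very high frequencies of the noise are removed by an exponential transform, as in \cite{HL,GUZ}. The others are replaced by free semicircular variables, using a theorem of Bandeira, Boedihardjo and van Handel \cite{BBH}. The resulting operator factorizes on the Fock space, a device related to Lehner's norm computation \cite{Le}, and the damping makes each factor invertible. Random matrix methods have recently been applied to lattice Anderson models in \cite{BDH,YY}; we do not use those results.

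Low frequencies and the nonlinearity call for unique continuation. For the Anderson Hamiltonian this was studied by Moench \cite{Mo} in dimensions one and two, and we know of no result in dimension three. After the exponential transform the coefficients are only H\"older continuous, a class in which unique continuation can fail \cite{Pl}. We prove it in Theorem \ref{thm:ucp}, by combining a matrix concentration inequality with a localization of Carleman estimates in the spirit of Koch and Tataru \cite{KT}. The passage to the cubic equation follows the strategy of \cite{JL}, which rests on the time analyticity of Hale and Raugel \cite{HR}. This last step uses compactness, so the constants in the nonlinear results are not explicit.

We write $\Hs^s$ and $\CC^s$ for Sobolev and Besov--H\"older spaces, and $\CC^{s-}=\bigcap_{\varepsilon>0}\CC^{s-\varepsilon}$. A norm without index is an $L^2$ norm or an operator norm. Frequencies belong to $2\pi\Z^3$. The letter $N$ denotes a large power of $2$, and
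\[R=N^{11/10},\qquad \|u\|_s=\|(N^2-\Delta)^{s/2}u\|\quad(s=0,\pm1,2).\]
We write $Y_N\prec\Psi_N$ if almost surely, for every $\varepsilon>0$, we have $Y_N\le N^\varepsilon\Psi_N$ for all large $N$. The general results that we quote are collected in the Appendix.

\section{The Anderson Hamiltonian in three dimensions}

\subsection{The form domain and a splitting of the noise}

Let $X=\Delta^{-1}\xi\in\CC^{1/2-}$, where $\Delta^{-1}$ ignores the zero mode, and let $X_2=(1-\Delta)^{-1}\wick{|\nabla X|^2}\in\CC^{1-}$. We take the following facts from \cite[Theorem 2.38, Lemmas 2.40 and 2.61, Propositions 2.53 and 2.57]{GUZ}. The operator there is $-H$, with $\xi$ replaced by $-\xi$. The value of $\sigma$ plays no role, and additive constants are absorbed in $\mathcal Z$.

\begin{proposition}\label{prop:GUZ}
Almost surely there are real $X_3\in\CC^{3/2-}$ and $\mathcal Z\in\CC^{-1/2-}$ with the following properties. With $W=X+X_2+X_3$, the form domain is $\Dom(\sqrt H)=e^W\Hs^1$, with equivalent norms, and
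\begin{equation}\label{form}
\|\sqrt H(e^Wu)\|^2=\int e^{2W}|\nabla u|^2+\langle\mathcal Z,|u|^2\rangle .
\end{equation}
Moreover $\|u\|_{L^\infty}\lesssim\|Hu\|^{1/2}\|\sqrt Hu\|^{1/2}$ on $\Dom(H)$.
\end{proposition}

In particular $H$ has compact resolvent and $\Dom(\sqrt H)\subset L^6$.

Let $Q_K=\{k:0<|k|_\infty\le K\}$, and let $\xi_K$ be the part of $\xi$ with frequencies in $Q_K$. We put
\[X_<=\Delta^{-1}\xi_R,\qquad X_>=X-X_<,\qquad c_R=\E|\nabla X_<|^2=\sigma^2\sum_{k\in Q_R}|k|^{-2}.\]
Suppose that a centred stationary field $Y$ lies in a Wiener chaos of order at most two, has frequencies $|k|\le K$, and has pointwise variance $V$. Bernstein's inequality and hypercontractivity give $\E\|Y\|_{L^\infty}^p\le C_pK^3V^{p/2}$. Applying this to dyadic blocks and using Borel--Cantelli, we get
\begin{equation}\label{gauss}
\|X_>\|_{L^\infty}\prec R^{-1/2},\qquad \|\nabla X_<\|_{L^\infty}\prec R^{1/2},\qquad \|\xi_K\|_{L^\infty}\prec K^{3/2}\quad(K=N^{1/2},R).
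\end{equation}

\begin{lemma}\label{lem:split}
There is a real function $h=h_N$ with $\|\nabla(W-h)\|_{L^\infty}\prec R^{1/2}$ such that, as forms on $\Hs^1$,
\begin{equation}\label{split}
e^hHe^h=-\dv(e^{2h}\nabla)+\xi_R+c_R+f+\dv(F+F').
\end{equation}
Here $f$ and $\dv(F+F')$ act by multiplication, $F'$ has no frequency with $|k|_\infty\le10N$, and in the $L^\infty$ norm
\[h\prec R^{-1/2},\quad e^{2h}-1-2X_>\prec R^{-1},\quad f\prec R^{1/2},\quad F\prec(N/R)^{1/2},\quad F'\prec1 .\]
\end{lemma}

\begin{proof}
Let $\mathsf P$ be a smooth Fourier cutoff, equal to $1$ for $|k|\le R$ and to $0$ for $|k|\ge2R$. Set
\[h=X_>+(1-\mathsf P)X_2,\qquad \ell=W-h=X_<+\mathsf PX_2+X_3 .\]
We have $\|(1-\mathsf P)X_2\|_{L^\infty}\prec R^{-1}$ and $\|\nabla\ell-\nabla X_<\|_{L^\infty}\prec1$, which gives the bounds involving $h$. Inserting $e^{-\ell}u$ in \eqref{form} yields $e^hHe^h=-\dv(e^{2h}\nabla)+Z$, where
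\[Z=e^{2h}|\nabla\ell|^2+\dv(e^{2h}\nabla\ell)+e^{-2\ell}\mathcal Z .\]

Call a distribution negligible if it equals $f+\dv F$ with $\|f\|_{L^\infty}\prec R^{1/2}$ and $\|F\|_{L^\infty}\prec R^{-1/2}$. A distribution whose $\CC^{-1/2-\varepsilon}$ norm is $O(R^{C\varepsilon})$ for every small $\varepsilon$ is negligible, as one sees by splitting it with $\mathsf P$. This applies to $\Delta X_3$. It also applies to $e^{-2\ell}\mathcal Z$, because $\ell$ is uniformly bounded and $\|\ell\|_{\CC^{1/2+2\varepsilon}}\lesssim R^{C\varepsilon}$. Modulo negligible terms we have
\[e^{2h}|\nabla\ell|^2\equiv|\nabla X_<|^2,\qquad \Delta\ell\equiv\xi_R-\mathsf P\wick{|\nabla X|^2},\qquad \dv((e^{2h}-1)\nabla\ell)\equiv2\dv(X_>\nabla X_<).\]
Hence $Z\equiv\xi_R+c_R+Z_2$, with the second chaos field
\[Z_2=(1-\mathsf P)\wick{|\nabla X_<|^2}-\mathsf P\big(2\nabla X_<\cdot\nabla X_>+\wick{|\nabla X_>|^2}\big)+2\dv(X_>\nabla X_<).\]

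The first two terms have frequencies $|l|\lesssim R$. In each of their products at least one factor has frequency $\gtrsim R$. By Wick's formula their Fourier coefficients therefore have variance $O(R^{-1})$. The $l$-th coefficient of the last term has variance
\[\lesssim|l|^2\sum_{k\in Q_R,\ |l-k|_\infty>R}|k|^{-2}|l-k|^{-4}\lesssim\min(R^{-1},R|l|^{-2}).\]
So the mean of $Z_2$ is negligible, and the dyadic block of $\nabla\Delta^{-1}Z_2$ at frequency $K$ has pointwise variance $\lesssim\min(K/R,R/K)$. We add the frequencies $|l|_\infty\le10N$ of this vector field to $F$, and call the remaining part $F'$.
\end{proof}

\subsection{The damped resolvent at high energy}

\begin{theorem}\label{thm:res}
Let $a\in C^\infty(\T^3)$ be non-negative and not identically zero. There is a deterministic $C=C(a,\sigma)$ such that almost surely, for all sufficiently large $\lambda$,
\[\|(H-\lambda^2-i\lambda a)^{-1}\|\le C\lambda^{-1}.\]
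\end{theorem}

In this subsection $\lambda\in[N,2N]$, and implicit constants depend only on $a$ and $\sigma$. We define
\[\gamma=\frac{\sigma^2\lambda}{4\pi},\qquad z=\lambda^2+i\gamma,\qquad \Gamma=(-\Delta-z)^{-1},\qquad M=(-\Delta-z-i\lambda a)^{-1}.\]
The operator $M$ is the expected approximation of the averaged resolvent. Its kernel is symmetric, and
\begin{equation}\label{resid}
\|M\|+\|\Gamma\|\lesssim N^{-1},\qquad M=\Gamma+i\lambda\Gamma aM=\Gamma+i\lambda Ma\Gamma .
\end{equation}
Let $Q'=Q_R\setminus Q_{\sqrt N}$ and $\xi'=\xi_R-\xi_{\sqrt N}$. Expanding in sines and cosines, we write $\xi'=\sum_\alpha g_\alpha A_\alpha$ with independent standard Gaussians $g_\alpha$ and real multiplication operators $A_\alpha$. We set
\[\Se(B)=\sum_\alpha A_\alpha BA_\alpha=\sigma^2\sum_{l\in Q'}e^{il\cdot x}Be^{-il\cdot x}.\]

We use two Fourier multipliers $w$ and $D$. Call a frequency \emph{low} if $|k|_\infty\le5N$, \emph{top} if $|k|_\infty>R-5N$, and \emph{middle} otherwise. Let
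\[w(k)^{-1}=N+\big||k|^2-\lambda^2\big|,\qquad D(k)^{-2}=N+\mu(k)\big||k|^2-\lambda^2\big|,\]
where $\mu=1$ on top frequencies and $\mu=N/R$ elsewhere. Then
\begin{equation}\label{wD}
|\Gamma|\lesssim w\le D^2\le\min\big(N^{-1},(R/N)w\big).
\end{equation}
The function $w$ varies by a bounded factor over bounded distances, so its lattice sums can be compared with integrals. For every cube $Q$ of side $2R$ this gives
\begin{equation}\label{sums}
\sum_kw(k)^2\lesssim1,\qquad \sum_{k\in Q}w(k)\lesssim R,\qquad \sum_{k\in Q}(N+|k|)w(k)^2\lesssim N .
\end{equation}

\subsubsection{The averaged resolvent}

\begin{lemma}\label{lem:M}
There is $\theta=\theta(a,\sigma)<1$ such that, for large $N$,
\begin{align}
\|\Se(M^*M)\|,\ \|\Se(MM^*)\|&\le\theta^2,\label{contr}\\
\|\Se(M)-c_R-i\gamma\|_{1\to-1}&\lesssim R^{-1}.\label{self}
\end{align}
\end{lemma}

\begin{proof}
We have $\sqrt z=\lambda+i\sigma^2/8\pi+O(N^{-1})$. The kernel of $\Gamma$ is the periodization of $\Phi(y)=e^{i\sqrt z|y|}/(4\pi|y|)$, which decays at a fixed exponential rate. Thus $\|\Gamma\delta_x\|\lesssim1$, and $\|M\delta_x\|\lesssim1$ by \eqref{resid}.

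\emph{Step 1.} We claim that
\begin{equation}\label{MG}
\sup_{x,y}|M(x,y)-\Gamma(x,y)|\lesssim1 .
\end{equation}
Use polar coordinates $(r,\vartheta)$ centred at $x$ in $\R^3$, and let $b=\exp(-\frac12\int_0^ra(x+\rho\vartheta)\,d\rho)$. Since $\partial_rb=-ab/2$,
\[(-\Delta-z-i\lambda a)(\Phi b)=\delta_x+\Phi\cdot\big(i(\sqrt z-\lambda)ab-\partial_r^2b-r^{-2}\Delta_\vartheta b\big).\]
The bracket is $O(1+r^2)$, so the periodization $e$ of the last term has $\|e\|\lesssim1$. Therefore $M\delta_x$ is the periodization of $\Phi b$ minus $Me$. We have $|Me(y)|\le\|M\delta_y\|\|e\|\lesssim1$, and $|b-1|\lesssim r$. This proves \eqref{MG}.

\emph{Step 2.} Evaluate the identity $\operatorname{Im}M=M^*(\gamma+\lambda a)M$ on the diagonal. By \eqref{MG} the left side is $\lambda/4\pi+O(1)$, so
\begin{equation}\label{ward}
\sigma^2\|M\delta_x\|^2=1-4\pi\|\sqrt a\,M\delta_x\|^2+O(N^{-1}).
\end{equation}
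By \eqref{resid}, $\|\sqrt a\,\Gamma\delta_x\|\lesssim\|\sqrt a\,M\delta_x\|$. Expand $\int a(x+y)|\sum_n\Phi(y+n)|^2dy$ over the unit cube. The double series converges uniformly in $\lambda$. For $n\ne n'$ the phase $|y+n|-|y+n'|$ has non-zero gradient almost everywhere, so the corresponding term tends to zero by the Riemann--Lebesgue lemma. The convergence is uniform in $x$, since the translates of $a$ form a compact set. The diagonal terms are at least $c\int a$.

It follows from \eqref{ward} that $\sigma^2\|M\delta_x\|^2\le\theta^2<1$ for all $x$. By Parseval's identity,
\[\langle u,\Se(M^*M)u\rangle\le\sigma^2\sum_{l\in2\pi\Z^3}\|M(e^{-il\cdot x}u)\|^2=\sigma^2\int|u(x)|^2\|M\delta_x\|^2dx\le\theta^2\|u\|^2 .\]
Since $M^*=\overline M$, the same holds for $MM^*$. This is \eqref{contr}.

\emph{Step 3.} The map $\Se$ multiplies kernels by $\sigma^2\sum_{l\in Q'}e^{il\cdot(x-y)}$. This is a difference of two cubic Dirichlet kernels, with $L^1$ norm $O(\log^3N)$. Hence $\|\Se(M-\Gamma)\|\lesssim\log^3N$ by \eqref{MG}. Up to an error $O(N^{1/2})$ from the omitted low modes, $\Se(\Gamma)$ is the multiplier
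\[\Sigma(k)=\sigma^2\sum_{|l|_\infty\le R}g(k+l),\qquad g(l)=(|l|^2-z)^{-1}.\]
It remains to show that $|\Sigma(k)-c_R-i\gamma|\lesssim(N^2+|k|^2)/R$.

For $|k|\ge R/4$ this follows from \eqref{sums}. For $|k|\le R/4$, split $g$ into an even part supported in $|l|\le R/2$ and an even part with second derivatives $O(R^{-4})$. The first contributes a sum independent of $k$. The cube is symmetric, so the second gives $|\Sigma(k)-\Sigma(0)|\lesssim|k|^2/R$. Finally
\[\Sigma(0)-c_R=\sigma^2\Big(g(0)+\sum_{l\ne0}(g(l)-|l|^{-2})\Big)+O(N^2/R).\]
The bracket is the value on the diagonal of the difference between $\Gamma$ and the Green function of $-\Delta$. It equals $i\sqrt z/4\pi+O(1)$.
\end{proof}

\subsubsection{The free model}

We shall compare $e^h(H-\lambda^2-i\lambda a)e^h$ with
\[\mathcal T=M^{-1}+\Se(M)+\xi'.\]
Let $c_\alpha$ be the creation operators on the full Fock space, so that $c_\alpha^*c_\beta=\delta_{\alpha\beta}$ and the $c_\alpha+c_\alpha^*$ are free semicircular variables. With $\Cr=\sum_\alpha A_\alpha\otimes c_\alpha$, the free version of $\mathcal T$ is
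\[\mathcal T_{\rm free}=M^{-1}+\Se(M)+\Cr+\Cr^*.\]

\begin{lemma}\label{lem:free}
The operator $D\mathcal T_{\rm free}D$ is invertible, and its inverse has norm $O(1)$.
\end{lemma}

\begin{proof}
For an operator $B$ on $L^2(\T^3)$ we have $\Cr^*B\Cr=\Se(B)$. Consequently
\[\mathcal T_{\rm free}=(1+\Cr^*M)\,M^{-1}\,(1+M\Cr),\]
and $\|M\Cr\|,\|M^*\Cr\|\le\theta$ by \eqref{contr}. So $\mathcal T_{\rm free}^{-1}=(1+M\Cr)^{-1}M(1+\Cr^*M)^{-1}$. Iterating \eqref{resid} once shows that $\|w^{-1/2}Mw^{-1/2}\|\lesssim1$. It therefore suffices to prove
\begin{equation}\label{geom}
\|D^{-1}(M\Cr)^pw^{1/2}\|\lesssim\theta^p\qquad(p\ge0),
\end{equation}
together with the same bound for $M^*$, whose proof is identical.

Let $m$ be a Fourier multiplier with $N\le m\lesssim w^{-1}$. By \eqref{resid},
\[\|m^{1/2}Mu\|\lesssim\|m^{1/2}wu\|+N^{1/2}\|Mu\|\lesssim\|m^{1/2}wu\| .\]
It follows that $\|m^{1/2}M\Cr u\|^2\lesssim\langle u,\Se(mw^2)u\rangle$. We apply this to $m_1=D^{-2}$ and $m_2=N+|k|$.

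By \eqref{sums}, $\Se(m_2w^2)\lesssim N$. Next, $m_1w^2\le Nw^2+(N/R)w+\mathbf 1_{\rm top}w$. At most $CR^2(N+|k|)$ of the points $k+l$, $l\in Q_R$, are top frequencies, and $w\lesssim R^{-2}$ at those points. Thus $\Se(m_1w^2)\lesssim m_2$. We have shown that
\[\|D^{-1}M\Cr\,m_2^{-1/2}\|\lesssim1,\qquad \|m_2^{1/2}M\Cr\|\lesssim N^{1/2}.\]
The case $p=0$ of \eqref{geom} is contained in \eqref{wD}. The case $p=1$ follows from $m_2w\lesssim1$. For $p\ge2$ the two bounds above give $N^{1/2}\theta^{p-2}\|w^{1/2}\|\lesssim\theta^p$.
\end{proof}

\subsubsection{Return to the white noise}

\begin{lemma}\label{lem:weighted}
Almost surely, for all large $N$ and all $\lambda\in[N,2N]\cap N^{-1}\Z$,
\begin{equation}\label{weighted}
(H-\lambda^2-i\lambda a)^{-1}=e^hD\,B\,De^h\qquad\text{with}\quad\|B\|\le C(a,\sigma).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: $D\mathcal TD$ has a bounded inverse.} Let $\Pi$ project on $|k|\le N^3$. We have $\|(1-\Pi)D\|\lesssim N^{-3}$. Both $\mathcal T$ and $\mathcal T_{\rm free}$ differ from $-\Delta-\lambda^2$ by an operator of norm at most $R^2$; for $\mathcal T$ this uses \eqref{gauss}. Hence, up to $o(1)$ in norm, each of $D\mathcal TD$ and $D\mathcal T_{\rm free}D$ is the direct sum of its compression to the range of $\Pi$ and the identity.

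We apply Theorem \ref{thm:BBH} to the self-adjoint dilation $\left(\begin{smallmatrix}0&Y\\Y^*&0\end{smallmatrix}\right)$ of $Y=\Pi D\mathcal TD\Pi$. By Lemma \ref{lem:free}, the spectrum of its free version is at distance $\gtrsim1$ from zero. By \eqref{wD} and \eqref{sums},
\[\varsigma^2\le\|D\Se(D^2)D\|\lesssim(R/N)^2=N^{1/5}.\]
Different Fourier modes of the noise occupy different diagonals of $Y$, so
\[\nu^2\lesssim\Big(\frac RN\Big)^2\max_{l\in Q'}\sum_{|k|,|k+l|\le N^3}w(k)w(k+l).\]
In the bipolar coordinates $r_1=|k|$, $r_2=|k+l|$ the volume element is $2\pi|l|^{-1}r_1r_2\,dr_1dr_2$. The sum is therefore $O(|l|^{-1}\log^2N)$, and $\nu^2\lesssim N^{-3/10}\log^2N$.

With $t=\log N$, the error in Theorem \ref{thm:BBH} is $O(N^{-1/40}\log^2N)$, and the exceptional probability is $e^{-\log^2N}$. A union bound over $\lambda$ and Borel--Cantelli give $\|(D\mathcal TD)^{-1}\|\lesssim1$.

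\emph{Step 2: the remainder is small.} Put $b=e^{2h}-1$. By \eqref{split},
\[e^h(H-\lambda^2-i\lambda a)e^h=\mathcal T+\mathcal V_1+\mathcal V_2+\mathcal V_3,\]
where
\begin{align*}
\mathcal V_1&=-2\dv(X_>\nabla)-2\lambda^2X_>,\qquad\qquad \mathcal V_2=\dv F',\\
\mathcal V_3&=-\dv((b-2X_>)\nabla)-\lambda^2(b-2X_>)-i\lambda ab+f+\dv F+\xi_{\sqrt N}+c_R+i\gamma-\Se(M).
\end{align*}
Multiplication by the divergence of a vector field $G$ has $1\to-1$ norm $\lesssim N^{-1}\|G\|_{L^\infty}$. So Lemma \ref{lem:split}, \eqref{gauss} and \eqref{self} give
\[\|\mathcal V_1\|_{1\to-1}\prec R^{-1/2},\qquad\|\mathcal V_2\|_{1\to-1}\prec N^{-1},\qquad\|\mathcal V_3\|_{1\to-1}\prec N^{-1}(N/R)^{1/2}.\]
On low, middle and top frequencies, the $0\to1$ norm of $D$ is $O(N^{1/2})$, $O((R/N)^{1/2})$ and $O(1)$ respectively. Because of their Fourier supports, $\mathcal V_2$ does not couple low to low frequencies, and $\mathcal V_1$ couples low frequencies only to top ones. Adding up the blocks, we obtain
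\[\|D(\mathcal V_1+\mathcal V_2+\mathcal V_3)D\|\prec(N/R)^{1/2}+R^{1/2}/N\lesssim N^{-1/20}.\]
A Neumann series completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:res}]
For $\lambda\in[N,2N]\cap N^{-1}\Z$, use \eqref{weighted} and $\|D\|^2\le N^{-1}$. Moving $\lambda$ by at most $N^{-1}$ changes $H-\lambda^2-i\lambda a$ by $O(1)$ in norm, which preserves the bound.
\end{proof}

\subsection{Unique continuation}

We work on the cylinder $\R\times\T^3$, with variable $y=(s,x)$. The form \eqref{form} is local. It therefore makes sense to say that $v\in e^W\Hs^1_{\rm loc}(\mathcal O)$ solves
\begin{equation}\label{ell}
-\partial_s^2v+Hv+Vv=0
\end{equation}
in an open set $\mathcal O$, by testing against compactly supported elements of $e^W\Hs^1(\mathcal O)$.

\begin{theorem}\label{thm:ucp}
Almost surely, the following holds for every connected open $\mathcal O\subset\R\times\T^3$ and every complex $V\in L^\infty_sL^3_x$. A solution of \eqref{ell} in $\mathcal O$ that vanishes on a non-empty open subset vanishes identically. In particular no eigenfunction of $H$ vanishes on a non-empty open set.
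\end{theorem}

Carleman estimates absorb potentials of size $o(N^{3/2})$, and the noise at frequency $N$ just exceeds this size. The missing gain comes from the following bound. For integers $0\le n\le N^{0.1}\log N$, let $\Pi_n$ project on the shell $\big||k|^2-nN^{1.9}\big|\le2N^{1.9}$. Its rank is $O(N^{2.9}\log N)$, and $\|\E(\Pi_n\xi_R\Pi_n)^2\|\le\sigma^2\operatorname{rank}\Pi_n$. Proposition \ref{prop:tropp} gives
\begin{equation}\label{shell}
\max_n\|\Pi_n\xi_R\Pi_n\|\prec N^{1.45}.
\end{equation}
The rest of the proof is deterministic. We take $y_0$, $r$, $\psi$ and $P=-e^{N\psi}\Delta_ye^{-N\psi}$ as in Proposition \ref{prop:carl}. The norms $\|\cdot\|_{\pm1}$ are now taken on the cylinder.

\begin{lemma}\label{lem:carl}
For large $N$ and $v\in\Hs^1$ supported in $\{r\le|y-y_0|\le2r\}$,
\[\|v\|_1\lesssim N^{1/2}\|(P+\xi_R)v\|_{-1}.\]
\end{lemma}

\begin{proof}
Let $q=(P+\xi_R)v$. Since $\xi_R=\dv\nabla X_<$, \eqref{gauss} gives $\|\xi_R\|_{1\to-1}\le N^{-0.44}$.

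Choose real cutoffs $\chi_j$ at scale $N^{-1/2}$, centred at points $y_j$ and with bounded overlap. We require that $\sum\chi_j^2=1$ on the support of $v$ and that they are supported in the annulus of Proposition \ref{prop:carl}. The maps $u\mapsto(\chi_ju)_j$ and $(u_j)_j\mapsto\sum\chi_ju_j$ are uniformly bounded for the norm $\|\cdot\|_1$, with square summation in $j$. By duality the same is true for $\|\cdot\|_{-1}$.

Let $P_j=-(\nabla-N\nabla\psi(y_j))^2$. The operators $P\chi_j-\chi_jP_j$ and $P_j\chi_j-\chi_jP$ are supported in $\operatorname{supp}\chi_j$ and have the form $O(N^{1/2})\nabla+O(N^{3/2})$. So they have $1\to-1$ norm $O(N^{-1/2})$, also after square summation.

The symbol $p_j$ of $P_j$ has real part $k_0^2+|k|^2-N^2|\nabla\psi(y_j)|^2$, where $k_0$ is dual to $s$. Let $\Theta_j$ project on $|\operatorname{Re}p_j|\le N^{1.9}$, and let $G_j=(1-\Theta_j)P_j^{-1}$. Then $\|G_j\|_{-1\to1}\lesssim N^{0.1}$. The noise does not depend on $s$, and for fixed $k_0$ the range of $\Theta_j$ lies in that of some $\Pi_n$. By \eqref{shell},
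\[\|\Theta_j\xi_R\Theta_j\|_{1\to-1}\le N^{-0.54}.\]

Define the corrector $g=\sum_j\chi_jG_j\chi_j\xi_Rv$. It satisfies $\|g\|_1\lesssim N^{-0.34}\|v\|_1$, and
\[P(v+g)=q-\sum_j\chi_j\Theta_j\xi_R\chi_jv+e,\qquad\|e\|_{-1}\lesssim N^{-0.84}\|v\|_1 .\]
In the sum we insert $\chi_jv=\Theta_j\chi_jv+G_jP_j\chi_jv$. The first part contributes $O(N^{-0.54}\|v\|_1)$. For the second we have
\[\Big(\sum_j\|P_j\chi_jv\|_{-1}^2\Big)^{1/2}\lesssim\|Pv\|_{-1}+N^{-1/2}\|v\|_1\lesssim\|q\|_{-1}+N^{-0.44}\|v\|_1,\]
so it contributes $O(N^{-0.34}\|q\|_{-1}+N^{-0.78}\|v\|_1)$. Altogether $\|P(v+g)\|_{-1}\lesssim\|q\|_{-1}+N^{-0.54}\|v\|_1$. We apply Proposition \ref{prop:carl} to $v+g$ and absorb the terms containing $\|v\|_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ucp}]
Suppose that $v=0$ on $B(y_0,r)$, where $r<1/10$ and $B(y_0,3r)\subset\mathcal O$. By connectedness, it suffices to show that $v=0$ on $B(y_0,3r/2)$.

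Let $u=e^{-h}v$. By Lemma \ref{lem:split}, its $\Hs^1$ norm on $B(y_0,2r)$ is $O(N)$, and with $b=e^{2h}-1$ it solves
\[(-\Delta_y+\xi_R+\mathcal W)u=0,\qquad\mathcal W=-\dv_y(b\nabla_y)+c_R+f+\dv(F+F')+e^{2h}V .\]
The embedding $\Hs^1(\T^3)\subset L^6$ gives $\|V\|_{1\to-1}\lesssim N^{-1}$. Therefore
\[\|e^{N\psi}\mathcal We^{-N\psi}\|_{1\to-1}\prec R^{-1/2}+RN^{-2}+N^{-1}\lesssim N^{-0.55}.\]

Let $\chi$ be a cutoff supported in $B(y_0,2r)$ and equal to $1$ on $B(y_0,3r/2)$. Let $\psi_*$ be the value of $\psi$ on the sphere of radius $3r/2$. The commutator of $\chi$ with the equation is supported where $\psi\le\psi_*$. Apply Lemma \ref{lem:carl} to $e^{N\psi}\chi u$ and absorb the term containing $\mathcal W$. We obtain
\[\|e^{N\psi}\chi v\|\lesssim N^Ce^{N\psi_*}.\]
Letting $N\to\infty$ shows that $v=0$ where $\psi>\psi_*$, as required. Eigenfunctions are covered by taking $v$ independent of $s$ and $V$ constant.
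\end{proof}

\subsection{Functional inequalities}

We fix a realization for which Theorem \ref{thm:ucp} holds. We also require Theorem \ref{thm:res} and Lemma \ref{lem:weighted} for $a\equiv1$ and for one bump function $a$ in each ball with rational centre and radius. From now on constants may depend on this realization.

\begin{proposition}\label{prop:packet}
For every non-empty open $\omega$ there are $\delta\in(0,1/2)$ and $C$ such that $\|u\|\le C\|u\|_{L^2(\omega)}$ for every $\lambda\ge0$ and every $u$ in the range of $\mathbf 1_{[\lambda-\delta,\lambda+\delta]}(\sqrt H)$.
\end{proposition}

\begin{proof}
Choose one of the bumps $a$ supported in $\omega$. For $\lambda\ge\lambda_0$, Theorem \ref{thm:res} gives $\|u\|\le C(\delta\|u\|+\|au\|)$, which is the claim if $\delta$ is small. After decreasing $\delta$, each window with $\lambda\le\lambda_0$ contains at most one of finitely many distinct eigenvalues. On each of these finite dimensional eigenspaces, $\|\cdot\|_{L^2(\omega)}$ is a norm by Theorem \ref{thm:ucp}.
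\end{proof}

The energy space is $\En=\Dom(\sqrt H)\times L^2$, with norm $(\|\sqrt Hu_0\|^2+\|u_1\|^2)^{1/2}$. We write $U=(u,\partial_tu)$. The next estimate is not sharp, but any positive gain is enough for us.

\begin{lemma}\label{lem:str}
If $\partial_t^2u+Hu=q$ on $[0,1]$, then
\[\|\mathbf 1_{[N,\infty)}(\sqrt H)u\|_{L^6([0,1]\times\T^3)}\lesssim N^{-1/10}\big(\|U(0)\|_\En+\|q\|_{L^1L^2}\big).\]
\end{lemma}

\begin{proof}
Let $\lambda\in[N,2N]$ be an integer. By \eqref{wD} and Proposition \ref{prop:sogge},
\[\|D\|_{L^2\to L^4}^2\lesssim\frac RN\sum_{n\ge1}\frac{n^{1/2}}{N+|n^2-\lambda^2|}\lesssim N^{-2/5}\log N .\]
We have $\mathbf 1_{[\lambda,\lambda+1]}(\sqrt H)\lesssim\lambda\operatorname{Im}(H-\lambda^2-i\lambda)^{-1}$. So \eqref{weighted} with $a\equiv1$ gives
\[\|\mathbf 1_{[\lambda,\lambda+1]}(\sqrt H)\|_{L^2\to L^4}\lesssim\lambda^{0.31}.\]

We now argue as in \cite{MSS}. Let $\varphi$ be spectrally supported where $\sqrt H\in[N,2N]$. Let $\rho$ be a Schwartz function with $|\rho|\ge1$ on $[0,1]$ and $\operatorname{supp}\hat\rho\subset[-1,1]$. Bernstein's inequality in $t$, Plancherel's theorem and Minkowski's inequality give
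\[\|\rho(t)e^{it\sqrt H}\varphi\|_{L^4_{t,x}}\lesssim N^{1/4}\|\hat\rho(\tau-\sqrt H)\varphi\|_{L^2_\tau L^4_x}\lesssim N^{0.56}\|\varphi\| .\]
By Proposition \ref{prop:GUZ}, $\|e^{it\sqrt H}\varphi\|_{L^\infty_{t,x}}\lesssim N^{3/2}\|\varphi\|$. H\"older's inequality then bounds the $L^6_{t,x}$ norm by $CN^{0.9}\|\varphi\|$. Dyadic summation and Duhamel's formula finish the proof.
\end{proof}

\section{Semilinear evolution equations}

In this section $\omega$ is any non-empty open subset of $\T^3$. A \emph{damping} is a function $a\in L^\infty$ with $a\ge0$ and $\operatorname{ess\,inf}_\omega a>0$. Except for Proposition \ref{prop:fail}, all statements hold on the single event of full probability fixed above.

\subsection{Linear equations}

Let $S(t)$ be the contraction semigroup on $\En$ of the equation $\partial_t^2u+Hu+a\partial_tu=0$.

\begin{theorem}\label{thm:lin}
\begin{enumerate}
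\item For every damping $a$ there are $C,\beta>0$ such that $\|S(t)\|\le Ce^{-\beta t}$ for $t\ge0$.
\item There are $T$ and $C$ such that every finite energy solution of $\partial_t^2u+Hu=0$ satisfies
\begin{equation}\label{obs}
\|U(0)\|_\En^2\le C\int_0^T\!\!\int_\omega|\partial_tu|^2 .
\end{equation}
\item For this $T$, the equation $\partial_t^2u+Hu=\mathbf 1_\omega q$ can be steered between any two states of $\En$ in time $T$. The control $q\in L^2([0,T]\times\omega)$ is a bounded linear function of the two states.
\end{enumerate}
\end{theorem}

\begin{proof}
1. Let $\mathcal A$ be the generator of $S$, and let $\mathcal A_0$ be the skew-adjoint generator for $a=0$. Take $\lambda\in\R$ and $U=(u_0,u_1)$ in their common domain, and let $G=(i\lambda-\mathcal A)U$. Taking the real part of $\langle G,U\rangle$ gives
\[\int a|u_1|^2\le\|G\|\|U\| .\]
Write $U=U'+U''$, where $U'$ is the spectral projection of $U$ for $-i\mathcal A_0$ on $[\lambda-\delta,\lambda+\delta]$. Then $\|U''\|\le\delta^{-1}(\|G\|+\|au_1\|)$.

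Since $H\ge1$, the vector $U'$ contains frequencies of only one sign. So $\|U'\|^2=2\|u_1'\|^2$, and Proposition \ref{prop:packet} applies to $u_1'$. Hence $\|U'\|\lesssim\|u_1\|_{L^2(\omega)}+\|U''\|$. Altogether
\[\|U\|\lesssim\|G\|+\|G\|^{1/2}\|U\|^{1/2},\]
uniformly in $\lambda$. As $\mathcal A$ has compact resolvent, $(i\lambda-\mathcal A)^{-1}$ exists and is uniformly bounded. Proposition \ref{prop:GP} gives the decay.

2. Take $a=\mathbf 1_\omega$ and $T$ with $\|S(T)\|\le1/2$. An undamped solution satisfies
\[U(T)=S(T)U(0)+\int_0^TS(T-t)(0,a\partial_tu)\,dt,\]
and $\|U(T)\|=\|U(0)\|$. This implies \eqref{obs}.

3. By \eqref{obs}, the adjoint of the map from controls to final states is bounded below. That map therefore has a bounded right inverse.
\end{proof}

Combining this with Proposition \ref{prop:miller} gives the following.

\begin{corollary}\label{cor:sh}
For every $T>0$, the equation $i\partial_tu=Hu+\mathbf 1_\omega q$ is exactly controllable in $L^2$ in time $T$. The equation $\partial_tu+Hu=\mathbf 1_\omega q$ is null controllable in $L^2$ in time $T$.
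\end{corollary}

Both the roughness of the potential and the dimension are needed.

\begin{proposition}\label{prop:fail}
Suppose that $\overline\omega$ misses a closed geodesic parallel to the $x_1$ axis. Then \eqref{obs} fails for all $T$ and $C$ in each of the following cases:
\begin{enumerate}
\item $H\ge1$ is replaced by $-\Delta+V\ge1$ on $\T^3$, with $V\in L^\infty$;
\item almost surely, $H$ is the Anderson Hamiltonian on $\T^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\lambda\in2\pi\Z\cap[N,2N]$ for each $N$. Let $\varphi=e^{i\lambda x_1}\chi$, where $\chi$ is a fixed normalized smooth function of the other variables and $\varphi=0$ on $\omega$. It suffices to show that the spectral measure of $(H-\lambda^2)/\lambda$ in $\varphi$ concentrates at $0$. Indeed, then $e^{it\sqrt H}\varphi-e^{it\lambda}\varphi\to0$ locally uniformly in $t$, and the solution with $\partial_tu=e^{it\sqrt H}\varphi$ violates \eqref{obs}.

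In case 1 we have $\|(H-\lambda^2)\varphi\|=O(1)$, which is enough.

In case 2, formula \eqref{form} holds with $W=X\in\CC^{1-}$ and $\mathcal Z\in\CC^{0-}$; see \cite{MO}. Now $\|X_>\|_{L^\infty}\prec R^{-1}$, $\|\nabla X_<\|_{L^\infty}\prec1$ and $\|\xi_R\|_{L^\infty}\prec R$. Let $\zeta=\lambda^2+i\lambda$. The computation of $Z$ in Lemma \ref{lem:split}, with $h=X_>$ and $\ell=X_<$, gives
\[e^h(H-\zeta)e^h=-\Delta-\zeta+\xi_R+\mathcal V,\qquad\|\mathcal V\|_{1\to-1}\prec R^{-1}.\]
Hence $\|w^{1/2}\mathcal Vw^{1/2}\|\prec N/R$. Let $\Pi$ project on $\big||k|^2-\lambda^2\big|\le N^{1.9}$. Proposition \ref{prop:tropp} gives $\|\Pi\xi_R\Pi\|\prec N^{0.95}$, and $w\le N^{-1.9}$ outside this shell. So $\|w^{1/2}\xi_Rw^{1/2}\|\to0$ as well. Consequently
\[\lambda\|(H-\zeta)^{-1}-(-\Delta-\zeta)^{-1}\|\to0 .\]
Thus $\lambda(H-\zeta)^{-1}\varphi-i\varphi\to0$, which is the required concentration.
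\end{proof}

\subsection{The cubic wave equation}

We consider real solutions. The map $u\mapsto u^3$ is Lipschitz from bounded subsets of $\Dom(\sqrt H)$ to $L^2$. As in \cite[Section 3.3]{GUZ}, equations \eqref{nlw} and \eqref{dnlw} are therefore globally well-posed in $\En$. Solutions of \eqref{dnlw} satisfy
\begin{equation}\label{energy}
E(u)(t_2)-E(u)(t_1)=-\int_{t_1}^{t_2}\!\!\int a|\partial_tu|^2 .
\end{equation}
On sets of bounded energy, $E(u)$ is comparable to $\|U\|_\En^2$.

\begin{theorem}\label{thm:nl}
Let $E_0>0$.
\begin{enumerate}
\item For every damping $a$ there is $\beta>0$, independent of $E_0$, and there is $C$, such that every solution of \eqref{dnlw} with $E(u)(0)\le E_0$ satisfies
\[E(u)(t)\le Ce^{-\beta t}E(u)(0)\qquad(t\ge0).\]
\item There are $T$ and $C$ such that every solution of \eqref{nlw} with $E(u)\le E_0$ satisfies
\[E(u)\le C\int_0^T\!\!\int_\omega|\partial_tu|^2 .\]
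\item There is $T$ such that any two states of energy at most $E_0$ are joined by a solution of $\partial_t^2u+Hu+u^3=\mathbf 1_\omega q$ on $[0,T]$, with $q\in L^2([0,T]\times\omega)$.
\end{enumerate}
\end{theorem}

We prepare the proof with two lemmas. A solution of \eqref{dnlw} is called \emph{complete} if it is defined and bounded in $\En$ on all of $\R$.

\begin{lemma}\label{lem:compact}
Let $u_n$ solve \eqref{dnlw} on $[-t_n,\infty)$ with uniformly bounded energy, where $t_n\to\infty$. Along a subsequence, $U_n(t)\to U(t)$ in $\En$ for every $t$, where $u$ is a complete solution. In particular, every complete solution has precompact range in $\En$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:str} with $q=-a\partial_tu_n-u_n^3$. The high frequency part of $u_n$ is uniformly small in $L^6_{t,x}$ on bounded time intervals. The low frequency part is uniformly Lipschitz in time with values in a finite dimensional space. Hence a subsequence converges in $L^6_{t,x}$ on bounded intervals to some $u\in L^\infty_tL^6_x$, and $u_n^3\to u^3$ in $L^1_{\rm loc}(\R;L^2)$. By Theorem \ref{thm:lin},
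\[U_n(t)=S(t+t_n)U_n(-t_n)-\int_{-t_n}^tS(t-s)(0,u_n^3)\,ds\ \longrightarrow\ -\int_{-\infty}^tS(t-s)(0,u^3)\,ds .\]
The limit is a complete solution. For the last assertion, take the $u_n$ to be time translates of one complete solution.
\end{proof}

\begin{lemma}\label{lem:rigid}
The only complete solution of \eqref{dnlw} is zero.
\end{lemma}

\begin{proof}
\emph{Step 1: complete solutions are analytic in time.} By Theorem \ref{thm:lin}, a bounded solution on $\R$ of the linear damped equation with source $q$ has $\En$ norm at most $C\|q\|_{L^\infty L^2}$.

By Lemma \ref{lem:compact}, the products $u(t)u(t')$ form a precompact subset of $L^3$. Each is thus the sum of a small function in $L^3$ and a uniformly bounded function. So for every $\varepsilon>0$,
\begin{equation}\label{small}
\|u(t)u(t')\varphi\|\le\varepsilon\|\sqrt H\varphi\|+C_\varepsilon\|\varphi\| .
\end{equation}
Let $M_k=\sup_t\|\partial_t^kU(t)\|_\En$, and note that $\|\partial_t^ku\|\le M_{k-1}$. Differentiate the equation $k\ge1$ times. Estimate $3u^2\partial_t^ku$ by \eqref{small}, and the other terms by $\Dom(\sqrt H)\subset L^6$. For small $\varepsilon$ this gives
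\[M_k\le\tfrac12M_k+CM_{k-1}+C\sum_{\substack{i+j+l=k\\ i,j,l<k}}\frac{k!}{i!\,j!\,l!}M_iM_jM_l ,\]
with $C$ independent of $k$. To justify the computation inductively, apply the same estimate first to the difference quotients of $\partial_t^{k-1}U$. These are bounded solutions, and we get a bound independent of the increment. So $M_k$ is finite, and the term $\frac12M_k$ can be absorbed.

By induction, $M_k/k!$ is at most the $k$-th Taylor coefficient of the solution $Y(\tau)$, with $Y(0)=M_0$, of
\[Y-M_0=2C\tau Y+2C\big(Y^3-M_0^3-3M_0^2(Y-M_0)\big).\]
This function is analytic near $0$ by the implicit function theorem. Hence $u$ extends holomorphically to a strip $|\operatorname{Im}t|<s_0$, as a bounded function with values in the complexified space $\Dom(\sqrt H)$.

\emph{Step 2: a complete solution of constant energy is zero.} By \eqref{energy}, $a\partial_tu=0$ for real $t$, hence in the whole strip. For real $t_0$, the function $v(s,x)=\partial_tu(t_0+is,x)$ therefore solves \eqref{ell} on $(-s_0,s_0)\times\T^3$, with $V=3u(t_0+is)^2\in L^\infty_sL^3_x$. It vanishes on $(-s_0,s_0)\times\omega$, so $v=0$ by Theorem \ref{thm:ucp}. Thus $u$ is stationary and $Hu+u^3=0$. Pairing with $u$ gives $u=0$.

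\emph{Step 3.} The energy of a complete solution is non-increasing and has a limit $E_-$ as $t\to-\infty$. By Lemma \ref{lem:compact}, a subsequence of the translates $u(\cdot-n)$ converges to a complete solution of constant energy $E_-$. Step 2 gives $E_-=0$, and so $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nl}]
1. Let $u_n$ be solutions with initial energy at most $E_0$, and let $t_n\to\infty$. By Lemmas \ref{lem:compact} and \ref{lem:rigid}, $U_n(t_n)\to0$. So for each $\varepsilon>0$ there is a time $t_1=t_1(E_0,\varepsilon)$ after which all these solutions satisfy $\|U\|_\En^2\le\varepsilon$. If $\beta$ is the rate in Theorem \ref{thm:lin}, then for $t\ge t_1$
\[\|U(t)\|_\En\le Ce^{-\beta(t-t_1)}\|U(t_1)\|_\En+C\varepsilon\int_{t_1}^te^{-\beta(t-s)}\|U(s)\|_\En\,ds .\]
For small $\varepsilon$, Gronwall's lemma gives decay of $\|U\|_\En$ at rate $\beta/2$. Since $E(u)(t_1)\le E(u)(0)$, the claim follows.

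2. Let $\tilde u$ solve \eqref{dnlw} with $a=\mathbf 1_\omega$ and the same data as $u$. The energy of $u$ is conserved. By part 1 we can choose $T=T(E_0)$ such that $\|\tilde U(T)\|_\En\le\frac12\|U(T)\|_\En$. The function $u$ solves \eqref{dnlw} with the source $a\partial_tu$, so Gronwall's lemma gives
\[\|U(T)-\tilde U(T)\|_\En\le C(E_0)\|\partial_tu\|_{L^2([0,T]\times\omega)}.\]
The two inequalities imply the claim.

3. The equation is reversible in time, so it suffices to steer a given state to zero. The feedback $q=-\partial_tu$ brings it into any prescribed neighbourhood of zero, in a time depending only on $E_0$ and that neighbourhood.

Now let $U_0$ be small, and let $T$ be as in Theorem \ref{thm:lin}. Given $u\in C([0,T];\Dom(\sqrt H))$, part 3 of that theorem provides a control $q$ such that the solution of $\partial_t^2v+Hv=-u^3+\mathbf 1_\omega q$ with data $U_0$ is at rest at time $T$. The pair $(v,q)$ is a bounded linear function of $(U_0,u^3)\in\En\times L^1L^2$. So $u\mapsto v$ is a contraction on a small ball, and its fixed point is the required solution.
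\end{proof}

\subsection{The cubic Schr\"odinger equation}

\begin{theorem}\label{thm:nls}
For every $T>0$ there is $\varepsilon>0$ with the following property. If $u_0,u_T\in\Dom(H)$ and $\|Hu_0\|+\|Hu_T\|\le\varepsilon$, then there is $q\in C^1([0,T];L^2)$ such that
\[i\partial_tu=Hu+|u|^2u+\mathbf 1_\omega q,\qquad u(0)=u_0,\qquad u(T)=u_T\]
has a solution in $\mathcal X=C([0,T];\Dom(H))\cap C^1([0,T];L^2)$.
\end{theorem}

\begin{proof}
We use a time cutoff as in \cite{EZ}. Let $0\le\rho\in C_c^\infty(0,T)$ be non-zero, and put
\[\mathcal G=\int\rho(t)e^{itH}\mathbf 1_\omega e^{-itH}dt .\]
By Corollary \ref{cor:sh} and duality, $\mathcal G$ is invertible on $L^2$. The map $s\mapsto e^{isH}\mathcal Ge^{-isH}$ is differentiable in norm, because it only translates $\rho$. The same is then true of its inverse, so $\mathcal G^{-1}$ is bounded on $\Dom(H)$.

Since $\Dom(H)\subset L^\infty$, the nonlinearity is a bounded cubic map from $\mathcal X$ to $C^1([0,T];L^2)$. An integration by parts in time shows that the Duhamel integral maps the latter space to $\mathcal X$. Given $u\in\mathcal X$, set
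\[q(t)=-i\rho(t)e^{-itH}\mathcal G^{-1}\Big(u_0-e^{iTH}u_T-i\int_0^Te^{isH}|u|^2u\,ds\Big).\]
The solution $v$ of $i\partial_tv=Hv+|u|^2u+\mathbf 1_\omega q$ with $v(0)=u_0$ satisfies $v(T)=u_T$. For small $\varepsilon$, the map $u\mapsto v$ is a contraction on a small ball of $\mathcal X$.
\end{proof}

\appendix
\section{Random matrices, Carleman estimates and control}

In the first two statements, $Y=Y_0+\sum_\alpha g_\alpha Y_\alpha$. The $Y_0,Y_\alpha$ are self-adjoint $n\times n$ matrices, $n\ge2$, and the $g_\alpha$ are independent standard Gaussians. We set
\[\varsigma^2=\Big\|\sum_\alpha Y_\alpha^2\Big\|,\qquad\nu^2=\sup_{\sum t_\alpha^2=1}\Big\|\sum_\alpha t_\alpha Y_\alpha\Big\|_{\rm HS}^2 .\]
Thus $\nu^2$ is the norm of the covariance matrix of the entries of $Y$.

\begin{theorem}[{\cite[Theorem 2.10]{BBH}}]\label{thm:BBH}
Let $Y_{\rm free}=Y_0\otimes1+\sum_\alpha Y_\alpha\otimes s_\alpha$, where $(s_\alpha)$ is a free semicircular family. With probability at least $1-e^{-t^2}$, every eigenvalue of $Y$ is within
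\[C\big((\nu\varsigma)^{1/2}(\log n)^{3/4}+\nu t\big)\]
of the spectrum of $Y_{\rm free}$. The constant $C$ is universal.
\end{theorem}

\begin{proposition}[{\cite{Tr}}]\label{prop:tropp}
$\mathbb P(\|Y-Y_0\|\ge t)\le2n\,e^{-t^2/2\varsigma^2}$.
\end{proposition}

\begin{proposition}[{\cite{LL,IP}}]\label{prop:carl}
Let $y_0\in\R\times\T^3$ and $0<r<1/10$. Let $\psi$ be smooth, with bounded derivatives, and equal to $e^{-\kappa|y-y_0|^2}$ near the annulus $\{r/2\le|y-y_0|\le3r\}$, with $\kappa$ sufficiently large. Put $P=-e^{N\psi}\Delta_ye^{-N\psi}$. For large $N$ and $v\in\Hs^1$ supported in the annulus,
\[\|v\|_1\le CN^{1/2}\|Pv\|_{-1}.\]
\end{proposition}

This is H\"ormander's estimate $\|v\|_2\le CN^{1/2}\|Pv\|_0$ shifted by one derivative. To obtain it, apply that estimate on a slightly larger annulus to a cutoff of $(N^2-\Delta_y)^{-1/2}v$. The commutators are $O(N^{-1}\|v\|_1)$ in $L^2$ and can be absorbed.

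\begin{proposition}[{\cite{So}}]\label{prop:sogge}
On $\T^3$, $\|\mathbf 1_{[n-1,n]}(\sqrt{-\Delta})\|_{L^2\to L^4}\le Cn^{1/4}$ for $n\ge1$.
\end{proposition}

\begin{proposition}[Gearhart--Pr\"uss, {\cite[Section V.1]{EN}}]\label{prop:GP}
A contraction semigroup on a Hilbert space decays exponentially if the resolvent of its generator exists and is uniformly bounded on the imaginary axis.
\end{proposition}

\begin{proposition}[{\cite{Mi1,Mi2}}]\label{prop:miller}
Let $A\ge1$ be self-adjoint and let $B$ be bounded. Suppose that $\partial_t^2u+Au=Bq$ is exactly controllable in its energy space in some time. Then in every positive time, $i\partial_tu=Au+Bq$ is exactly controllable and $\partial_tu+Au=Bq$ is null controllable.
\end{proposition}

\begin{thebibliography}{99}\small
\bibitem{AC} R. Allez and K. Chouk. The continuous Anderson Hamiltonian in dimension two. arXiv:1511.02718.
\bibitem{AL} N. Anantharaman and M. L\'eautaud. Sharp polynomial decay rates for the damped wave equation on the torus. \emph{Anal. PDE} 7, 2014.
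\bibitem{BBH} A. Bandeira, M. Boedihardjo and R. van Handel. Matrix concentration inequalities and free probability. \emph{Invent. Math.} 234, 2023.
\bibitem{BDZ} N. Barashkov, F. De Vecchi and I. Zachhuber. Invariant Gibbs measure for Anderson nonlinear wave equation. arXiv:2309.01635.
\bibitem{BLR} C. Bardos, G. Lebeau and J. Rauch. Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary. \emph{SIAM J. Control Optim.} 30, 1992.
\bibitem{BDH} A. Black, R. Drogin and F. Hern\'andez. Self-consistent equations and quantum diffusion for the Anderson model. Preprint, 2025.
\bibitem{BG} N. Burq and P. G\'erard. Condition n\'ecessaire et suffisante pour la contr\^olabilit\'e exacte des ondes. \emph{C. R. Acad. Sci. Paris} 325, 1997.
\bibitem{DW} A. Debussche and H. Weber. The Schr\"odinger equation with spatial white noise potential. \emph{Electron. J. Probab.} 23, 2018.
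\bibitem{DLZ} B. Dehman, G. Lebeau and E. Zuazua. Stabilization and control for the subcritical semilinear wave equation. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 36, 2003.
\bibitem{DJZ} F. De Vecchi, X. Ji and I. Zachhuber. Stochastic Hartree NLS in 3d coming from a many-body quantum system with white noise potential. arXiv:2505.01157.
\bibitem{EN} K.-J. Engel and R. Nagel. \emph{One-parameter semigroups for linear evolution equations}. Springer, 2000.
\bibitem{EY} L. Erd\H os and H.-T. Yau. Linear Boltzmann equation as the weak coupling limit of a random Schr\"odinger equation. \emph{Comm. Pure Appl. Math.} 53, 2000.
\bibitem{EZ} S. Ervedoza and E. Zuazua. A systematic method for building smooth controls for smooth data. \emph{Discrete Contin. Dyn. Syst. B} 14, 2010.
\bibitem{GUZ} M. Gubinelli, B. Ugurcan and I. Zachhuber. Semilinear evolution equations for the Anderson Hamiltonian in two and three dimensions. arXiv:1807.06825. Numbering refers to the 2018 version.
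\bibitem{HL} M. Hairer and C. Labb\'e. A simple construction of the continuum parabolic Anderson model on $\R^2$. \emph{Electron. Commun. Probab.} 20, 2015.
\bibitem{HR} J. Hale and G. Raugel. Regularity, determining modes and Galerkin methods. \emph{J. Math. Pures Appl.} 82, 2003.
\bibitem{IP} O. Imanuvilov and J.-P. Puel. Global Carleman estimates for weak solutions of elliptic nonhomogeneous Dirichlet problems. \emph{Int. Math. Res. Not.}, 2003.
\bibitem{JL} R. Joly and C. Laurent. Stabilization for the semilinear wave equation with geometric control condition. \emph{Anal. PDE} 6, 2013.
\bibitem{KT} H. Koch and D. Tataru. Carleman estimates and unique continuation for second-order elliptic equations with nonsmooth coefficients. \emph{Comm. Pure Appl. Math.} 54, 2001.
\bibitem{La} C. Labb\'e. The continuous Anderson Hamiltonian in $d\le3$. \emph{J. Funct. Anal.} 277, 2019.
\bibitem{Le} F. Lehner. Computing norms of free operators with matrix coefficients. \emph{Amer. J. Math.} 121, 1999.
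\bibitem{LL} J. Le Rousseau and G. Lebeau. On Carleman estimates for elliptic and parabolic operators. \emph{ESAIM Control Optim. Calc. Var.} 18, 2012.
\bibitem{Mi1} L. Miller. Controllability cost of conservative systems: resolvent condition and transmutation. \emph{J. Funct. Anal.} 218, 2005.
\bibitem{Mi2} L. Miller. The control transmutation method and the cost of fast controls. \emph{SIAM J. Control Optim.} 45, 2006.
\bibitem{MSS} G. Mockenhaupt, A. Seeger and C. Sogge. Local smoothing of Fourier integral operators and Carleson--Sj\"olin estimates. \emph{J. Amer. Math. Soc.} 6, 1993.
\bibitem{Mo} N. Moench. Preprint on unique continuation for the continuous Anderson operator in dimensions one and two, 2025.
\bibitem{MO} A. Mouzard and E. M. Ouhabaz. A simple construction of the Anderson operator via its quadratic form in dimensions two and three. arXiv:2309.02821.
\bibitem{MZ1} A. Mouzard and I. Zachhuber. Strichartz inequalities with white noise potential on compact surfaces. arXiv:2104.07940.
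\bibitem{MZ2} A. Mouzard and I. Zachhuber. Nonlinear Schr\"odinger equations with spatial white noise potential on full space for $d\le3$. arXiv:2604.15226.
\bibitem{Pl} A. Pli\'s. On non-uniqueness in Cauchy problem for an elliptic second order differential equation. \emph{Bull. Acad. Polon. Sci.} 11, 1963.
\bibitem{Ra} J. Ralston. Solutions of the wave equation with localized energy. \emph{Comm. Pure Appl. Math.} 22, 1969.
\bibitem{RT} J. Rauch and M. Taylor. Exponential decay of solutions to hyperbolic equations in bounded domains. \emph{Indiana Univ. Math. J.} 24, 1974.
\bibitem{So} C. Sogge. Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds. \emph{J. Funct. Anal.} 77, 1988.
\bibitem{Tr} J. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} 12, 2012.
\bibitem{YY} F. Yang and J. Yin. Delocalization and bulk universality for finite-volume Anderson models at weak disorder. arXiv:2612.36895.
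\end{thebibliography}
\end{document}
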